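# Scalar curvature rigidity of compact symmetric spaces, and a Schwarz lemma without spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact symmetric space and every normal homogeneous space is extremal for scalar curvature under distance-nonincreasing maps, and rigid if its Ricci curvature is positive. This settles the length version of a conjecture of Gromov, including the case of compact Lie groups. No assumption on spin structures or on the Euler characteristic is made. The results follow from a sharp Schwarz lemma for scalar curvature. Its proof deforms the metric and the map together, and amplifies any violation of the sharp inequality until it contradicts Llarull's inequality for the sphere.

## 1. Introduction

Manifolds are closed and connected, maps are smooth, and $n\ge2$.

Call an oriented Riemannian manifold $(N^n,g_0)$ *extremal* if, for every oriented $(M^n,g)$ and every 1-Lipschitz map $u:M\to N$ of nonzero degree,
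$$\operatorname{scal}_g\ge \operatorname{scal}_{g_0}\circ u\quad\Longrightarrow\quad \operatorname{scal}_g=\operatorname{scal}_{g_0}\circ u .$$
Call it *rigid* if, in addition, every such $u$ is a Riemannian covering. We impose no spin condition.

Gromov conjectured that compact symmetric spaces are extremal, even for area-nonincreasing maps. In particular he asked whether bi-invariant metrics on compact Lie groups are extremal [Gr1, Gr2].

### Previous results

Under spin hypotheses, Dirac operators give such theorems, usually for area-nonincreasing maps, for the following targets:

- spheres (Llarull [Ll], refined by Listing [Li]);
- Hermitian symmetric spaces (Min-Oo [MO]);
- manifolds with nonnegative curvature operator and $\chi\neq0$, and symmetric spaces $G/K$ with $\operatorname{rk}G-\operatorname{rk}K\le1$ (Goette–Semmelmann [GS]);
- normal homogeneous spaces of equal rank (Goette [Go]);
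- large classes of 4-manifolds with $\sec\ge0$ (Bettiol–Goodman [BG]).

These proofs need a nonzero index. For odd spheres, spectral flow provides a substitute [LSW], which Shi [Sh] used to solve the odd-dimensional spin long neck problem. Lockman and Zeidler [LZ] recently extended this idea to products of convex hypersurfaces, such as $S^3\times S^3$. For general compact Lie groups, for instance $SU(3)$, the global result known to me is that of Sun and Dai [SD], in which the competing metric is left-invariant.

Without spin, the sphere was treated in dimension four in [CWXZ], and recently in all dimensions by G. Wang, J. Wang, Xie and Zhu. We use the following consequence of their theorem.

**Theorem S** ([WWXZ, Theorem 1.2]; for spin manifolds [Ll, Li]). *If $(Y^d,g)$ is oriented and $F:Y\to S^d$ has nonzero degree, then $\operatorname{scal}_g>d(d-1)\|dF\|^2$ cannot hold everywhere.*

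Here $\|dF\|$ is the operator norm. Any dimensional constant in place of $d(d-1)$ would suffice for us. When $M$ is spin, for example when $M$ is a Lie group, only the classical case is needed.

### New results

**Theorem A.** *An oriented manifold $(N^n,g_0)$ is extremal in each of the following cases, and it is rigid if also $\operatorname{Ric}>0$.*

1. *$\sec\ge0$ and $\nabla\operatorname{Ric}=0$. This includes compact symmetric spaces, compact Lie groups with bi-invariant metrics, and Einstein manifolds with $\sec\ge0$.*
2. *$N=G/H$, with the metric induced by a bi-invariant metric on a compact connected Lie group $G$.*
3. *$\sec>0$ and $|\nabla\operatorname{Ric}|^2\le\frac49n(n-1)^2(\min\sec)^3$ at each point. This includes a $C^3$-neighbourhood of the standard metric on $S^n$, $\mathbb{CP}^k$, $\mathbb{HP}^k$ and $\mathbb{OP}^2$.*

For example, on any symmetric space of compact type, $g\ge g_0$ and $\operatorname{scal}_g\ge\operatorname{scal}_{g_0}$ imply $g=g_0$. In the nonorientable case, pass to the orientation cover.

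In the next theorem the dimension, topology and injectivity radius of the target are arbitrary. We write $|du|^2=\operatorname{tr}_g u^*h$.

**Theorem B (Schwarz lemma).** *Let $\kappa>0$, and suppose that $(N,h)$ satisfies either*
$$\sec\le\frac{\kappa}{n-1},\qquad\text{or}\qquad \sec\ge0\ \text{ and }\ \operatorname{Ric}\le\kappa h .$$
*Let $(M^n,g)$ be oriented, and let $u:M\to N$ satisfy $u_*[M]\neq0$ in $H_n(N;\mathbb Q)$. If $\operatorname{scal}_g\ge\kappa|du|^2$, then equality holds, $\operatorname{Ric}_g=\kappa\,u^*h$, and $\nabla du=0$.*

Both theorems come from one criterion. Call a Riemannian metric $q$ on $N$ *$n$-admissible* if there is a Riemannian metric $h$ on $N$ such that, with $\mathcal D=\nabla^q-\nabla^h$,
$$\sum_{i,j}\operatorname{Rm}^h(p_i,p_j,p_j,p_i)+\Big|\sum_i\mathcal D(p_i,p_i)\Big|_h^2\le\sum_{i,j}h(p_i,p_j)\,q(p_i,p_j)\tag{1.1}$$
for all vectors $p_1,\dots,p_n$ in any tangent space. Our sign convention makes the first sum nonnegative on the sphere.

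For a function $P$ on $M$, let $\lambda(g,P)$ be the lowest eigenvalue of $-4\Delta_g+\operatorname{scal}_g-P$.

**Theorem C.** *Let $q$ be $n$-admissible and let $u:(M^n,g)\to N$.*

1. *If $\lambda(g,\operatorname{tr}_gu^*q)>0$, then for every $L$ there are a metric $\hat g$ and a map $\hat u$ homotopic to $u$ with $\lambda(\hat g,L\operatorname{tr}_{\hat g}\hat u^*q)>0$.*
2. *If $M$ is oriented and $u_*[M]\ne0$ in $H_n(N;\mathbb Q)$, then $\lambda(g,\operatorname{tr}_gu^*q)\le0$.*

We do not prove the area version of Gromov's conjecture, which without spin is open even for spheres [WWXZ]. A partial result appears at the end of Section 5.

### The idea

Fix a measure $\mu$ on $M$, and let $R(g,\mu)$ be Perelman's weighted scalar curvature [Pe]. Let $\tau_\mu(u)$ be the weighted tension field. Along the formal flow $\partial_tg=u^*h$, $\partial_tu=K^{-1}\tau_\mu(u)$, one has, with $u_i=du(e_i)$,
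$$\partial_t\big(R(g,\mu)-K|du|^2\big)=|\nabla du|^2+|\tau_\mu(u)|^2+K|u^*h|^2-\sum\operatorname{Rm}^h(u_i,u_j,u_j,u_i).$$
In the setting of Theorem B with $K>\kappa$, this is at least $c|du|^4$. The surplus lets $K$ grow slowly without bound.

This is only motivation, and we never solve the flow. We replace it by a discrete scheme made of scalar equations, whose solutions are smooth in every dimension. The error estimates are pointwise and independent of the geometry of $M$.

Each scalar step is a variant of Schoen and Yau's regularized Jang equation and their scalar curvature identity [SY]. Other recent uses of prescribed mean curvature on non-spin manifolds are described in [Bi]. The curvature condition comes from the Bochner argument of DeTurck–Koiso [DK] and Hamilton [Ha]. Harmonic map flow was used for Llarull-type rigidity by Lee and Tam [LT].

## 2. Weighted scalar curvature and graphs

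For a smooth positive measure $\mu=e^{-f}d\mathrm{vol}_g$, put
$$R(g,\mu)=\operatorname{scal}_g+2\Delta f-|df|^2,\qquad \operatorname{div}_\mu Y=\operatorname{div}_gY-Y(f).$$
The operator $\operatorname{div}_\mu$ depends only on $\mu$.

**Lemma 1.** *For some $\mu$ we have $R(g,\mu)-P\equiv\lambda(g,P)$. For every $\mu$ and every vector field $Z$,*
$$\lambda(g,P)\ge\min_M\big(R(g,\mu)-P+2\operatorname{div}_\mu Z-|Z|^2\big).$$

*Proof.* If $\mu=\psi^2d\mathrm{vol}_g$, then $R(g,\mu)=\operatorname{scal}_g-4\Delta\psi/\psi$. For the first claim, let $\psi$ be the positive first eigenfunction. For the second, the quadratic form of the operator, evaluated at $\phi\psi$, equals
$$\int\big(4|d\phi|^2+(R(g,\mu)-P)\phi^2\big)\,d\mu .$$
Now use $\int2\phi^2\operatorname{div}_\mu Z\,d\mu=-\int4\phi Z(\phi)\,d\mu\le\int(4|d\phi|^2+|Z|^2\phi^2)\,d\mu$. ∎

We shall use the weighted Bochner identity
$$\operatorname{div}_\mu(\nabla_YY)=Y(\operatorname{div}_\mu Y)+\operatorname{tr}(\nabla Y\circ\nabla Y)+(\operatorname{Ric}+\nabla^2f)(Y,Y).\tag{2.1}$$

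Given smooth functions $v$ and $\rho>0$, define
$$\tilde g=g+\rho^2dv^2,\quad W=\sqrt{1+\rho^2|dv|_g^2},\quad X=\frac{\rho\nabla v}{W},\quad H=\operatorname{div}_\mu X,\quad B=\frac{\rho\nabla^2v}{W},$$
where $\nabla$ belongs to $g$. Also put
$$x=|X|_g=\rho|dv|_{\tilde g}<1,\qquad \ell=x\,|d\log\rho|_{\tilde g}.$$
Then $W=(1-x^2)^{-1/2}$, and $|d\phi|_{\tilde g}^2=|d\phi|_g^2-X(\phi)^2$ for every function $\phi$.

**Lemma 2.** *With unmarked norms taken in $\tilde g$,*
$$R(\tilde g,\mu)-R(g,\mu)\ge H^2+2X(H)+|B|^2-3\ell|B|-\ell^2,\tag{2.2}$$
$$|\tilde\nabla^2\phi-\nabla^2\phi|\le x|d\phi|_g(|B|+3\ell),\qquad |\rho\tilde\nabla^2v-B/W|\le3x^2\ell.\tag{2.3}$$

*Proof.* Put $\mathcal P(Y)=(\operatorname{div}_\mu Y)^2+2Y(\operatorname{div}_\mu Y)$. In a local orthonormal frame with $[e_i,e_j]=\sum c_{ij}^ke_k$,
$$R(g,\mu)=-\sum_i\mathcal P(e_i)-\tfrac14\sum(c_{ij}^k)^2-\tfrac12\sum c_{ij}^kc_{ik}^j.\tag{2.4}$$
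For $f=0$, this follows by summing (2.1) over $Y=e_i$ and using Koszul's formula. Introducing $f$ adds $2\Delta f-|df|^2$ to both sides.

Inequality (2.2) is trivial in the interior of $\{dv=0\}$. By continuity it suffices to prove it where $p=|dv|_g>0$. Take $e_1=\nabla v/p$ and write $\rho p=\tan\theta$. Then $X=\sin\theta\,e_1$, and $\tilde e_1=\cos\theta\,e_1,e_2,\dots,e_n$ is $\tilde g$-orthonormal.

Let $A$ be the second fundamental form of the level sets of $v$ in $g$, and let $\top$ denote restriction to them. For $j,k\ge2$ we have $c_{jk}^1=0$ and $c_{1j}^1=-e_j\log p$. So the terms containing the index 1 in the last two sums of (2.4) contribute $-|A|^2-|(d\log p)^\top|^2$. For $\tilde g$ they contribute $-\cos^2\theta|A|^2-|(d\log(p\cos\theta))^\top|^2$. The other terms in those sums do not change. Direct expansion gives
$$\mathcal P(\sin\theta\,e_1)+\mathcal P(\cos\theta\,e_1)=\mathcal P(e_1)-(e_1\theta)^2 .$$
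Set $\alpha=d\log p$ and $\omega=d\log\rho$, so that $d\theta=\sin\theta\cos\theta\,(\alpha+\omega)$. We obtain
$$R(\tilde g,\mu)-R(g,\mu)=\mathcal P(X)+\sin^2\theta|A|^2+(e_1\theta)^2+|\alpha^\top|^2-|\cos^2\theta\,\alpha^\top-\sin^2\theta\,\omega^\top|^2 .$$

In the $\tilde g$-orthonormal frame, for $j,k\ge2$,
$$B_{jk}=\sin\theta\,A_{jk},\qquad B_{1j}=\sin\theta\cos\theta\,\alpha(e_j),\qquad B_{11}=\sin\theta\cos^2\theta\,\alpha(e_1).$$
Let $b=(\sum_{j\ge2}B_{1j}^2)^{1/2}$. The last two terms of the curvature identity sum to at least $2b^2-2b\ell-\ell^2$. Also $(e_1\theta)^2\ge(\tilde e_1\theta)^2\ge B_{11}^2-2|B_{11}|\ell$. Since $2(b+|B_{11}|)\le3|B|$, we get (2.2).

The formula for the difference of two Levi-Civita connections gives
$$\tilde\nabla^2\phi=\nabla^2\phi-X(\phi)B-\rho^2\big[\langle dv,d\phi\rangle_{\tilde g}(\omega\otimes dv+dv\otimes\omega)-\langle\omega,d\phi\rangle_{\tilde g}\,dv\otimes dv\big].$$
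The last term has norm at most $3x\ell|d\phi|_{\tilde g}$. Since $\nabla^2v-X(v)B=B/(\rho W)$, both inequalities in (2.3) follow. ∎

Let $1<K<2<L$ and $0<\gamma<1$. A *profile* is a smooth nondecreasing function $k:[0,\infty)\to[K,2L]$ such that
$$\sigma k'(\sigma)\le\gamma\ \text{ for all }\sigma,\qquad k\text{ is constant and at least }L\text{ on }[\gamma^2,\infty).\tag{2.5}$$

**Lemma 3.** *Let $k$ be a profile, let $s\ge1$ and $\delta>0$, and assume $\gamma^2(1+4s^2L^2)\le1$. Given $g$, $\mu$ and smooth functions $\phi$ and $r\ge0$, there are smooth functions $v,\rho$ with $|v-\phi|<\pi\delta/2$ and*
$$\rho=s\,k(r+|dv|_{\tilde g}^2),\qquad sH=\delta\tan\frac{v-\phi}{\delta}.$$

*Proof.* Put $z=|dv|_{\tilde g}$. The first equation amounts to
$$|dv|_g^2=\frac{z^2}{1-s^2k(r+z^2)^2z^2}.$$
As a function of $z^2$, the right side is an increasing diffeomorphism from $[0,(s\max k)^{-2})$ onto $[0,\infty)$. So $z^2$ and $\rho$ are smooth functions of $(r,|dv|_g^2)$.

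The field $X$ is a positive multiple of $\nabla v$, and its length $s\,k(r+z^2)z$ has positive derivative with respect to $|dv|_g$. Thus the second equation is a scalar elliptic equation in divergence form. Where $|dv|_g\ge1$ we have $z\ge\gamma$, so $\rho$ is constant.

We use the continuity method, replacing $\phi$ by $t\phi$ for $0\le t\le1$. For $t=0$ take $v=0$. The linearization is invertible because the right side is strictly increasing in $v$. It remains to prove a priori bounds, which may depend on all the data.

At a maximum of $v-t\phi$, ellipticity gives $H[v]\le H[t\phi]\le C$. Similarly $H[v]\ge-C$ at a minimum. Hence $v-t\phi$ stays in a compact subinterval of $(-\pi\delta/2,\pi\delta/2)$.

Suppose $|dv|_g$ has a maximum greater than 1. Near that point $\rho$ is constant. With the positive definite endomorphism $E=I-X\otimes X$,
$$\nabla X=E\circ B,\qquad \nabla_XX=E(\nabla\log W).$$
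So $\operatorname{tr}(\nabla X\circ\nabla X)\ge0$, and $\operatorname{div}_\mu(\nabla_XX)\le0$ at the maximum. By (2.1), $X(H)\le C$ there. But
$$sX(H)=(1+s^2H^2/\delta^2)\,X(v-t\phi).$$
Therefore $X(v)=x|dv|_g\le C$ at that point, which bounds $|dv|_g$.

The equation is now uniformly elliptic. The interior $C^{1,\alpha}$ estimate for divergence form equations and Schauder theory [GT, Chapters 13 and 6] bound all higher derivatives. ∎

## 3. One step of the deformation

Let $q,h$ satisfy (1.1). The condition is unchanged when $h$ is scaled, so we may assume $q<h<s^2q$ for a constant $s>1$. Put
$$q_1=\frac{s^2q-h}{s^2-1},\qquad q_2=\frac{h-q}{s^2-1}.$$
Then $q=q_1+q_2$ and $h=q_1+s^2q_2$. The product of Nash embeddings for $q_1$ and $q_2$ gives $N\subset\mathbb R^m$ with
$$q(\xi,\xi)=|\xi|^2,\qquad h(\xi,\xi)=|\mathsf s\xi|^2,\qquad \mathsf s=\operatorname{diag}(s_1,\dots,s_m),\quad s_a\ge1 .$$
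In Sections 3 and 4, maps to $N$ are regarded as maps to $\mathbb R^m$. Thus $|du|^2=\operatorname{tr}_gu^*q$, and $\nabla^2u$ is the componentwise Hessian.

Let $\mathrm{II}^q$ and $\mathrm{II}^h$ be the second fundamental forms of $N$ for the two flat ambient metrics. For a map $\phi:M\to N$, put
$$S=\phi^*\mathrm{II}^h,\qquad T=\operatorname{tr}\phi^*\mathrm{II}^q.$$
The decomposition $\mathrm{II}^q=\mathrm{II}^h-\mathcal D$ is orthogonal for the second ambient metric. By the Gauss equation, (1.1) becomes
$$|\mathsf sT|^2-|\mathsf sS|^2\le\langle\phi^*h,\phi^*q\rangle=\sum_{a,b}s_a^2\langle d\phi_a,d\phi_b\rangle^2 .\tag{3.1}$$
The right side is at least $|d\phi|^4/n$.

For a profile $k$, define
$$\Psi(\sigma)=\int_0^\sigma k,\qquad \mathcal E_k(g,u)=\Psi(|du|_g^2)+\gamma|\nabla^2u|_g^2,\qquad \beta=\frac{2\sqrt m}{L}.$$
Note that $\Psi$ is convex.

**Proposition 4.** *Fix $K\in(1,2)$. For every sufficiently large $L$ there are $\gamma,c>0$ with the following property. For every profile $k$ and every $u:(M^n,g)\to N$ with $|du|_g\le\beta$, there are $\hat g\ge g$ and $\hat u$ homotopic to $u$ such that $|d\hat u|_{\hat g}\le\beta$ and*
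$$\lambda\big(\hat g,\ \mathcal E_k(\hat g,\hat u)+c|d\hat u|_{\hat g}^4\big)\ge\lambda\big(g,\mathcal E_k(g,u)\big).$$

*Proof.* We choose $L$ large first and then $\gamma$ small. Constants $C_0$ depend only on $n$, the embedding and $\mathsf s$. Constants $C,c$, and those implicit in $O(\cdot)$, may also depend on $K$ and $L$. **No constant depends on $\gamma,k,M,g$ or $u$.** All estimates are pointwise.

Write $\lambda=\lambda(g,\mathcal E_k(g,u))$. By Lemma 1, fix $\mu$ with $R(g,\mu)=\lambda+\mathcal E_k(g,u)$.

**Step 1. Construction.** We replace the components $u_a$ by new functions $v_a$, one at a time. Set $\delta=\beta^{1/4}$ and
$$g_{(0)}=g,\qquad \Phi^a=(v_1,\dots,v_a,u_{a+1},\dots,u_m).$$
Write $|\cdot|_a$ and $\nabla_a$ for the norm and connection of $g_{(a)}$. At stage $a$, apply Lemma 3 to $g_{(a-1)}$ with $s=s_a$, $\phi=u_a$ and
$$r=r_a=\sum_{b\ne a}|d\Phi_b^{a-1}|_{a-1}^2 .$$
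With $w_a=v_a-u_a$, this gives
$$g_{(a)}=g_{(a-1)}+s_a^2k_a^2\,dv_a^2,\quad k_a=k(r_a+z_a^2),\quad z_a=|dv_a|_a,\quad s_aH_a=\delta\tan\frac{w_a}{\delta}.$$
Let $W_a,X_a,x_a,B_a,\ell_a$ be the associated quantities from Section 2. The metrics increase with $a$, so norms of covariant tensors decrease.

Put $\hat g=g_{(m)}$. From now on, unmarked norms and derivatives refer to $\hat g$. Let $\tau=|dv|$.

Take $\gamma\le1/L$. Either $z_a\le\gamma$, or $k_a\ge L$ and $s_ak_az_a=x_a<1$. In both cases $z_a\le1/L$, so $\tau\le\beta/2$. Moreover
$$|w|\le2\sqrt m\,\delta,\qquad |w_a|\le s_a|H_a|.$$

For large $L$ we have $\beta\le1$, and the segment from $u$ to $v$ lies in a fixed compact tubular neighbourhood of $N$ on which the nearest point projection $\Pi$ is smooth and $\|D\Pi\|\le2$. Define
$$\hat u=\Pi\circ v,\qquad y=v-\hat u .$$
Then $\hat u$ is homotopic to $u$, and $|d\hat u|\le2\tau\le\beta$. Let $S,T$ be the tensors in (3.1) for $\hat u$ and $\hat g$. They satisfy $|S|+|T|\le C_0|d\hat u|^2\le 4C_0\tau^2$.

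Finally set $H=(H_1,\dots,H_m)$ and
$$\zeta_a=\frac{dv_a}{W_a},\qquad D=\sum_a|\zeta_a-du_a|_{a-1}^2,\qquad \mathcal B^2=\sum_a|B_a|_a^2,\qquad \Theta_a=|\nabla_a^2\Phi^a|_a .$$
We measure all errors against the quantity $Q\ge0$ defined by
$$Q^2=\mathcal B^2+\gamma\Theta_0^2+|H|^2+D+\tau^4 .$$

**Step 2. Hessian bounds.** Every component of $\Phi^a$ has gradient at most 1 in $g_{(a)}$. By (2.3),
$$|\nabla_a^2v_a|_a\le|B_a|_a+3\ell_a,\qquad \Theta_a\le\Theta_{a-1}+C(|B_a|_a+\ell_a).$$
Differentiating $k_a$ and using (2.5) gives
$$\ell_a=s_az_a|dk_a|_a\le2s_a\gamma\big(\Theta_{a-1}+|\nabla_a^2v_a|_a\big).$$
For small $\gamma$, absorption and induction on $a$ yield $\ell_a\le C\gamma(\Theta_0+\mathcal B)$. Apply (2.3) to $v_a$ at each later stage, and then use the chain rule. We get
$$\ell_a\le C\sqrt\gamma\,Q,\qquad |\nabla^2v|+|\nabla^2\hat u|+|\nabla^2y|\le CQ.\tag{3.2}$$
Summing (2.2) over $a$ therefore gives
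$$R(\hat g,\mu)-R(g,\mu)\ge|H|^2+2\sum_aX_a(H_a)+\mathcal B^2-C\sqrt\gamma\,Q^2.\tag{3.3}$$

**Step 3. The change of energy.** Below, $\varepsilon=C_0L^{-1/2}$ for a sufficiently large $C_0$, and $L$ is so large that $\varepsilon\le1/6$.

Since $X_a(v_a)\ge0$, we have $X_a(w_a)\ge-\beta$. Differentiating the equation for $v_a$ and using $\beta/\delta^2=\sqrt\beta$ gives
$$2X_a(H_a)=\frac2{s_a}\Big(1+\frac{s_a^2H_a^2}{\delta^2}\Big)X_a(w_a)\ge\frac2{s_a}X_a(w_a)-\varepsilon H_a^2 .$$
In $g_{(a-1)}$, the field $X_a$ is dual to $s_ak_a\zeta_a$, and $|\zeta_a|_{a-1}=z_a$. Hence
$$\frac2{s_a}X_a(w_a)=k_a\Big(z_a^2-|du_a|_{a-1}^2+|\zeta_a-du_a|_{a-1}^2+2(W_a-1)z_a^2\Big).$$
Here $2(W_a-1)\ge x_a^2=s_a^2k_a^2z_a^2$.

Let $E_a=\Psi(|d\Phi^a|_a^2)$. We have $|d\Phi^a|_a^2=r_a+z_a^2-\sum_{b\ne a}X_a(\Phi_b^a)^2$. Using the convexity of $\Psi$ twice,
$$k_a\big(z_a^2-|du_a|_{a-1}^2\big)\ge\Psi(r_a+z_a^2)-E_{a-1}\ge E_a-E_{a-1}+k(|d\Phi^a|_a^2)\sum_{b\ne a}X_a(\Phi_b^a)^2 .$$
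Summing over $a$,
$$2\sum_aX_a(H_a)\ge\Psi(\tau^2)-\Psi(|du|_g^2)+D+\mathcal G-\varepsilon|H|^2,\tag{3.4}$$
where
$$\mathcal G=\sum_a\Big(s_a^2k_a^3z_a^4+k(|d\Phi^a|_a^2)\sum_{b\ne a}X_a(\Phi_b^a)^2\Big).$$

Next we estimate the cost of projecting to $N$. Since $y$ is normal to $N$ at $\hat u$, we have $\langle dy,d\hat u\rangle=-\langle y,T\rangle$. Thus
$$|d\hat u|^2\le\tau^2+2\langle y,T\rangle .$$
Write $y=w+(u-\hat u)$. The chord $u-\hat u$ has length at most $2|w|$, so its normal component at $\hat u$ is at most $C_0|w|^2$. Therefore
$$\langle y,T\rangle\le|H||\mathsf sT|+C_0L^{-2}|H|^2 .$$
With $\hat k=k(|d\hat u|^2)\le2L$, convexity gives
$$\Psi(|d\hat u|^2)-\Psi(\tau^2)\le2\hat k|H||\mathsf sT|+\varepsilon|H|^2\le(1-2\varepsilon)|H|^2+\frac{\hat k^2|\mathsf sT|^2}{1-3\varepsilon}.$$
Combine this with (3.3), (3.4) and $\gamma|\nabla^2\hat u|^2\le C\gamma Q^2$. We obtain
$$R(\hat g,\mu)-\mathcal E_k(\hat g,\hat u)-\lambda\ge\mathcal B^2+\gamma\Theta_0^2+\varepsilon|H|^2+D+\mathcal G-\frac{\hat k^2|\mathsf sT|^2}{1-3\varepsilon}-C\sqrt\gamma\,Q^2.\tag{3.5}$$

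**Step 4. Estimates where $\tau\le2\sqrt m\,\gamma$.** We have $z_m\le\tau$, so $x_m\le C\tau$ and $g_{(m-1)}=(1+O(\tau^2))\hat g$ as quadratic forms. Downward induction gives, for every $a$,
$$z_a+x_a\le C\tau,\qquad g_{(a)}=(1+O(\tau^2))\hat g .$$
Recall that $\tau^2\le Q$. It follows that $|dv-du|\le C(\sqrt D+\tau^3)\le CQ$. Since $dy=(I-D\Pi_v)dv$ and $(I-D\Pi_u)du=0$, we get
$$|d\Phi^a-dv|\le CQ,\qquad |dy|=|dv-d\hat u|\le CQ.\tag{3.6}$$

Put $k_*=k(\tau^2)$. For all $t\ge0$,
$$\tau\,|k(t^2)-k_*|\le C|t-\tau|.$$
For $t\ge\tau/2$ this follows from (2.5), and for $t<\tau/2$ from $k\le2L$. By (3.6), each of $k_a$, $k(|d\Phi^a|_a^2)$ and $\hat k$ equals $k(t^2)$ for some $t=\tau+O(Q)$. So each of these numbers $k_\bullet$ satisfies
$$\tau|k_\bullet-k_*|\le CQ.\tag{3.7}$$
By (2.3) and (3.2), $B_a=s_ak_a\nabla^2v_a+O(\tau^2Q)$. Consequently
$$X_a=s_ak_*\nabla v_a+O(Q),\qquad \tau\,|B_a-s_ak_*\nabla^2v_a|\le CQ^2.\tag{3.8}$$
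In particular, $X_a(\Phi^a_b)=s_ak_*\langle dv_a,dv_b\rangle+O(\tau Q)$. Using (3.6), (3.7) and $\tau^3Q\le\tau Q^2$, we conclude that
$$\begin{aligned}\mathcal G&=k_*^3\langle\hat u^*h,\hat u^*q\rangle+O(\tau Q^2),\\ \hat k^2|\mathsf sT|^2&=k_*^2|\mathsf sT|^2+O(\tau Q^2),\\ |d\hat u|^4&=\tau^4+O(\tau Q^2).\end{aligned}\tag{3.9}$$

**Step 5. Recovering the second fundamental form.** To use (3.1), we must extract $k_*^2|\mathsf sS|^2$ from $\mathcal B^2$. This is possible up to a divergence.

Fix a smooth function $\chi_0:[0,\infty)\to[0,1]$ equal to 1 on $[0,1]$ and to 0 on $[3,\infty)$. Set $\chi=\chi_0(\tau^2/(m\gamma^2))$. Step 4 applies on the support of $\chi$. By (2.5) and (3.2),
$$\tau\,|d(\chi k_*)|\le CQ .$$
Write $S=\sum_{a,b}S_{ab}(v)\,dv_a\otimes dv_b$, where $S_{ab}=\mathrm{II}^h(\partial_a\Pi,\partial_b\Pi)$ are fixed smooth $\mathbb R^m$-valued functions on the tubular neighbourhood. Define a smooth vector field on $M$ by
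$$Z=-\chi k_*\sum_{a,b}s_a^{-1}\big\langle\mathsf sS_{ab}(v),\ \mathsf s\,dy(\nabla v_b)\big\rangle X_a .$$

Compute its divergence from $\operatorname{div}_\mu(\phi X_a)=\phi H_a+X_a(\phi)$. No derivative of the density of $\mu$ appears except through $H_a$. On the support of $\chi$,
$$|X_a|+|\nabla v_b|\le C\tau,\qquad |dy|+|H_a|+|\nabla^2v|+|\nabla^2y|\le CQ .$$
So the term containing $H_a$ is $O(\tau Q^2)$. So are the terms in which $X_a$ differentiates $\chi k_*$, $S_{ab}(v)$ or $\nabla v_b$. In the remaining term $X_a$ differentiates $dy$, and we apply (3.8). Since $|Z|\le C\tau^2Q$, we have on all of $M$
$$2\operatorname{div}_\mu Z-|Z|^2=-2\chi k_*^2\langle\mathsf s\nabla^2y,\mathsf sS\rangle+O(\gamma Q^2).\tag{3.10}$$

Let $B=(B_1,\dots,B_m)$, so that $|B|\le\mathcal B$. By Cauchy–Schwarz,
$$\mathcal B^2\ge(\mathcal B-\chi k_*|\mathsf sS|)^2+2\chi k_*\langle B,\mathsf sS\rangle-\chi^2k_*^2|\mathsf sS|^2 .$$
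By (3.8), replacing $B$ here by $k_*\mathsf s\nabla^2v$ costs $O(\gamma Q^2)$. The tensor $\nabla^2\hat u-S$ takes values tangent to $N$, so
$$\langle\mathsf s\nabla^2v,\mathsf sS\rangle=|\mathsf sS|^2+\langle\mathsf s\nabla^2y,\mathsf sS\rangle .$$
Add (3.10) and use $2\chi-\chi^2\ge\chi$. This gives
$$\mathcal B^2+2\operatorname{div}_\mu Z-|Z|^2\ge(\mathcal B-\chi k_*|\mathsf sS|)^2+\chi k_*^2|\mathsf sS|^2-C\gamma Q^2.\tag{3.11}$$

**Step 6. Conclusion.** We claim that, for large $L$,
$$\mathcal F:=\mathcal G+\chi k_*^2|\mathsf sS|^2-\frac{\hat k^2|\mathsf sT|^2}{1-3\varepsilon}\ge c\tau^4-C\gamma Q^2.\tag{3.12}$$

If $\tau\ge\sqrt m\,\gamma$, then $z_a\ge\tau/\sqrt m\ge\gamma$ for some $a$, and so $k_a\ge L$. Hence
$$\mathcal F\ge(m^{-2}L^3-C_0L^2)\tau^4\ge\tau^4 .$$

If $\tau\le\sqrt m\,\gamma$, then $\chi=1$. By (3.9) and (3.1),
$$\mathcal F\ge k_*^2\Big(\frac{K-1}{n}-C_0\varepsilon\Big)|d\hat u|^4-C\gamma Q^2 .$$
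The bracket is positive for large $L$, and the last line of (3.9) gives (3.12). All conditions imposed on $L$ are independent of $\gamma$.

Combining (3.5), (3.11) and (3.12),
$$\begin{aligned}R(\hat g,\mu)&-\mathcal E_k(\hat g,\hat u)-\lambda+2\operatorname{div}_\mu Z-|Z|^2\\&\ge(\mathcal B-\chi k_*|\mathsf sS|)^2+\gamma\Theta_0^2+\varepsilon|H|^2+D+c\tau^4-C\sqrt\gamma\,Q^2 .\end{aligned}$$
Since $\mathcal B^2\le2(\mathcal B-\chi k_*|\mathsf sS|)^2+C\tau^4$, the right side is at least $(c_1-C\sqrt\gamma)Q^2$, with $c_1>0$ independent of $\gamma$. For small $\gamma$ this is at least $c_1\tau^4/2\ge c_1|d\hat u|^4/32$. Lemma 1 finishes the proof. ∎

## 4. Proof of Theorem C

**Part 1.** Choose $K\in(1,2)$ with $\lambda(g,K|du|^2)>0$. It suffices to treat large $L$. Take $\gamma$ and $c$ from Proposition 4.

Because $\int_0^{\gamma^2}d\sigma/\sigma=\infty$, there is a profile $k^{(0)}$ equal to $K$ near 0 and to $L$ on $[\gamma^2,\infty)$. For the metric $t^{-1}g$ with small $t>0$, we have $|du|\le\beta$, and the operator $-4\Delta+\operatorname{scal}-\mathcal E_{k^{(0)}}$ equals
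$$t\big(-4\Delta_g+\operatorname{scal}_g-K|du|_g^2-t\gamma|\nabla^2u|_g^2\big).$$
Fix $t$ so small that its lowest eigenvalue $\lambda_0$ is positive.

Let $J$ be a positive integer and put $\eta=L/J$. Each $k^{(j)}=k^{(0)}+j\eta$, for $0\le j\le J$, is a profile with the same $K,L,\gamma$. Moreover
$$\mathcal E_{k^{(j+1)}}=\mathcal E_{k^{(j)}}+\eta|du|^2\le\mathcal E_{k^{(j)}}+c|du|^4+\frac{\eta^2}{4c}.$$
Starting from $(t^{-1}g,u)$, apply Proposition 4 successively with $k^{(0)},\dots,k^{(J-1)}$. The resulting pair satisfies
$$\lambda\big(\hat g,\mathcal E_{k^{(J)}}(\hat g,\hat u)\big)\ge\lambda_0-\frac{J\eta^2}{4c}=\lambda_0-\frac{L^2}{4cJ}.$$
This is positive for large $J$. Since $k^{(J)}\ge L$, we have $\mathcal E_{k^{(J)}}(\hat g,\hat u)\ge L|d\hat u|^2$, which proves part 1.

**Part 2.** We use a theorem of Serre [Se, Chapter V]: on a finite complex, every integral cohomology class of odd degree $d$ has a nonzero multiple that is pulled back from the generator of $H^d(S^d)$.

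Suppose that $\lambda(g,|du|^2)>0$, and first let $n$ be odd. By Serre's theorem there is a smooth $F:N\to S^n$ with $\deg(F\circ u)\neq0$. Apply part 1 with $L\ge n(n-1)\operatorname{Lip}(F)^2$. Since $\frac{4(n-1)}{n-2}\ge4$, the operator
$$-\tfrac{4(n-1)}{n-2}\Delta_{\hat g}+\operatorname{scal}_{\hat g}-L|d\hat u|_{\hat g}^2$$
has positive lowest eigenvalue. Let $\psi>0$ be its first eigenfunction and put $\bar g=\psi^{4/(n-2)}\hat g$. Then
$$\operatorname{scal}_{\bar g}>L|d\hat u|_{\bar g}^2\ge n(n-1)\|d(F\circ\hat u)\|_{\bar g}^2 ,$$
contradicting Theorem S.

If $n$ is even, choose $F:N\times S^1\to S^{n+1}$ with $\deg(F\circ(u\times\mathrm{id}))\ne0$. Apply part 1 with $L\ge n(n+1)\operatorname{Lip}(F)^2$. Give $M\times S^1$ the metric $\hat g+r^2d\theta^2$. The lowest eigenvalue of $-4\Delta+\operatorname{scal}-L|d(\hat u\times\mathrm{id})|^2$ is then $\lambda(\hat g,L|d\hat u|^2)-Lr^{-2}$, which is positive for large $r$. The same conformal change in dimension $n+1$ contradicts Theorem S. ∎

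We record an immediate consequence of the Rayleigh characterization:
$$\operatorname{scal}_g\ge P\ \text{ and }\ \lambda(g,P)\le0\quad\Longrightarrow\quad\operatorname{scal}_g\equiv P.\tag{4.1}$$

## 5. Proofs of Theorems A and B

Both sides of (1.1) are invariant under the action of $O(n)$ on $(p_1,\dots,p_n)$. So we may assume $p_i=t_i\epsilon_i$, where the $\epsilon_i$ with $t_i\neq0$ are $h$-orthonormal. Let $K_{ij}$ be the corresponding sectional curvatures. The first sum in (1.1) is then $\sum_{i\ne j}K_{ij}t_i^2t_j^2$.

### Proof of Theorem B

Under either hypothesis, $2t_i^2t_j^2\le t_i^4+t_j^4$ gives
$$\sum_{i\ne j}K_{ij}t_i^2t_j^2\le\kappa\sum_it_i^4.\tag{5.1}$$
So $q=\kappa h$ is $n$-admissible. By Theorem C and (4.1), $\operatorname{scal}_g=\kappa|du|^2$.

By Theorem C again, $(g,u)$ maximizes $\lambda(g,\kappa|du|^2)$ among nearby pairs. This eigenvalue is simple and equal to zero, with constant eigenfunction. Its first variation therefore gives
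$$\int_M\Big(-\langle\operatorname{Ric}_g-\kappa u^*h,\dot g\rangle+2\kappa\langle\operatorname{tr}\nabla du,\dot u\rangle\Big)=0$$
for all $\dot g,\dot u$. Hence $\operatorname{Ric}_g=\kappa u^*h$ and $u$ is harmonic. The Eells–Sampson Bochner formula and (5.1) now give
$$0=\int_M\Big(|\nabla du|^2+\kappa|u^*h|^2-\sum\operatorname{Rm}^h(u_i,u_j,u_j,u_i)\Big)\ge\int_M|\nabla du|^2 .\qquad∎$$

### Proof of Theorem A

**Cases 1 and 3.** Take $h=g_0$, and complete the $\epsilon_i$ to an orthonormal basis. Then
$$\sum_i\operatorname{Ric}(\epsilon_i,\epsilon_i)t_i^4-\sum_{i\ne j}K_{ij}t_i^2t_j^2=\sum_{i<j}K_{ij}(t_i^2-t_j^2)^2.\tag{5.2}$$

In case 1, let $q=\operatorname{Ric}+\eta g_0$ with $\eta>0$. This metric is parallel, so $\mathcal D=0$, and (5.2) shows that it is admissible.

In case 3, let $q=\operatorname{Ric}$. Then
$$\operatorname{Ric}(\mathcal D(\xi,\xi),\xi')=(\nabla_\xi\operatorname{Ric})(\xi,\xi')-\tfrac12(\nabla_{\xi'}\operatorname{Ric})(\xi,\xi).$$
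By the contracted Bianchi identity, $\operatorname{tr}_{g_0}\mathcal D=0$. So $\sum_i\mathcal D(p_i,p_i)$ depends only on the trace-free part $P^\circ$ of $\sum_ip_i\otimes p_i$. Let $\kappa_0$ be the least sectional curvature at the point. Since $\operatorname{Ric}\ge(n-1)\kappa_0g_0$,
$$\Big|\sum_i\mathcal D(p_i,p_i)\Big|^2\le\frac{9|\nabla\operatorname{Ric}|^2}{4(n-1)^2\kappa_0^2}|P^\circ|^2\le n\kappa_0|P^\circ|^2=\kappa_0\sum_{i<j}(t_i^2-t_j^2)^2 .$$
Together with (5.2), this proves (1.1).

Apply Theorem C, and let $\eta\to0$ in case 1. In both cases, for every map $u$ of nonzero degree,
$$\lambda(g,\operatorname{tr}_gu^*\operatorname{Ric}_{g_0})\le0.\tag{5.3}$$

Now let $u$ be 1-Lipschitz with $\operatorname{scal}_g\ge\operatorname{scal}_{g_0}\circ u$. Let $t_i\le1$ be the singular values of $du$, with target directions $\epsilon_i$. Then
$$\operatorname{scal}_g\ge\operatorname{scal}_{g_0}\circ u\ge\sum_it_i^2\operatorname{Ric}(\epsilon_i,\epsilon_i)=\operatorname{tr}_gu^*\operatorname{Ric}_{g_0}.$$
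By (5.3) and (4.1), equality holds throughout. This proves extremality, and also
$$(1-t_i^2)\operatorname{Ric}(\epsilon_i,\epsilon_i)=0\quad\text{for all }i.\tag{5.4}$$
If $\operatorname{Ric}>0$, then $u$ is a local isometry, hence a Riemannian covering.

**Case 2.** Pull back the principal $H$-bundle $G\to N$, with its canonical connection, to a bundle $Y\to M$. Let $U:Y\to G$ be the bundle map, and give $Y$ the connection metric with the same fibre metric as $G$. Then $U$ is 1-Lipschitz. The orientations of $G$ and $N$ orient the fibres, so $Y$ is oriented and $\deg U=\deg u$. Replace $Y$ by a component on which $U$ has nonzero degree. This component still maps onto $M$.

Let $\Omega$ be the curvature of the canonical connection, and let $\tilde\epsilon_i$ be the horizontal lifts of the $\epsilon_i$. O'Neill's formula, applied to $Y$ and to $G$, gives
$$\operatorname{scal}_Y-\operatorname{scal}_G=\operatorname{scal}_g-\operatorname{scal}_{g_0}+\tfrac14\sum_{i,j}(1-t_i^2t_j^2)\,|\Omega(\tilde\epsilon_i,\tilde\epsilon_j)|^2\ge0 .$$
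By case 1 for $G$, the left side vanishes. Hence $\operatorname{scal}_g=\operatorname{scal}_{g_0}$.

Suppose some $t_i<1$. By (5.4) for $U$, we have $\operatorname{Ric}_G(\tilde\epsilon_i,\tilde\epsilon_i)=0$, so the left-invariant extension of $\tilde\epsilon_i$ is central. It is a parallel horizontal field, and it descends to a nonzero parallel field on $N$. This is impossible if $\operatorname{Ric}_{g_0}>0$. In that case $u$ is therefore a Riemannian covering. ∎

**Remark (area-nonincreasing maps).** Let $n\ge3$, and let $N$ have $\sec\ge0$ and $\operatorname{Ric}=\kappa g_0$ with $\kappa>0$. Then rigidity also holds for area-nonincreasing maps with $\|du\|<\sqrt{n-1}$. Indeed, if the largest singular value satisfies $1<t_1^2<n-1$, then
$$|du|^2\le t_1^2+(n-1)t_1^{-2}<n.$$
So $|du|^2\le n$ everywhere, with equality only where $du$ is an isometry. If $\operatorname{scal}_g\ge n\kappa$ and $\deg u\ne0$, Theorem B forces equality everywhere.
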